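# Complete devil's staircase and incommensurate phases of the chiral clock model at non-zero temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** The three-dimensional $p$-state chiral clock model with $p\ge4$ and strong in-layer coupling is analysed rigorously at a fixed low temperature. The wave number is shown to be a continuous non-decreasing function of the chirality. It locks in at every commensurate value and is locally constant outside a set of dimension zero. For $p\ge7$ this holds for all wave numbers between those of the ferromagnetic and the chiral phase. For $p=4,5,6$ it holds outside two margins which are exponentially small in $J/k_BT$. At incommensurate wave numbers the model has quasiperiodic pure phases and no periodic one.

## 1. Introduction

Short-range interactions can produce layered structures with very long periods. A basic question is whether thermal fluctuations alone can generate a complete devil's staircase of such structures [1]. A standard test case is the $p$-state chiral clock model [2],

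$$H=-J_0\sum_\alpha\sum_{\langle ij\rangle}\cos\theta(n_{i,\alpha}-n_{j,\alpha})-J\sum_{i,\alpha}\cos\theta(n_{i,\alpha}-n_{i,\alpha+1}+\Delta),\qquad\theta=\frac{2\pi}{p}.\tag{1}$$

Here $\alpha\in\mathbb Z$ numbers the layers, $i\in\mathbb Z^2$, $n_{i,\alpha}\in\mathbb Z_p$ and $0\le\Delta\le1$.

In a ground state layer $\alpha$ has a uniform value $s_\alpha$. The *steps* $d_\alpha=s_{\alpha+1}-s_\alpha$ equal 0 for $\Delta<\frac12$ and 1 for $\Delta>\frac12$. At the multiphase point $\Delta=\frac12$ all sequences of steps 0 and 1 are degenerate. The most evenly spaced sequences with a density $\rho$ of steps 1 are

$$s_\alpha=\lfloor\rho\alpha+\phi\rfloor \bmod p,\tag{2}$$

with wave number $\theta\rho$. Rational $\rho$ give the structure combination phases. For example, $\rho=\frac14,\frac12,\frac23$ give $\langle4\rangle,\langle2\rangle,\langle12\rangle$.

Yeomans [3] applied the expansion of Fisher and Selke [4] to general $p$. Pleimling, Neubert and Siems [5] corrected this calculation. Using a positivity argument of Seno, Rabson and Yeomans [6], they found for $p=4$ that all structure combination phases appear as $T\to0$. Their method gives the leading term of a formal series for each phase. The remainder is not bounded, and so the phase diagram at a fixed $T>0$ is left undetermined.

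Rigorous contour methods exist for periodic phases of the ANNNI model [7], and general layered models have been reduced to one-dimensional ground state problems [8]. We know of no proof of a complete staircase at fixed temperature for the ANNNI or the chiral clock model.

Such a proof is given below for every $p\ge4$. With $K=J/k_BT$ and $K_0=J_0/k_BT$, the only assumption is

$$K\ge A,\qquad K_0\ge AK,\tag{3}$$

where the large constant $A$ depends only on $p$. Section 2 reduces the equilibrium states to layered states. Section 3 controls the transfer-matrix method to all orders, uniformly in the length of the layer sequence. The phase diagram is derived in section 4 and stated as a theorem in section 4.4. Section 5 contains the conclusions.

## 2. The low temperature states

Energies are measured in units of $k_BT$. An axial bond has energy $U_\Delta(d)=-K\cos\theta(d-\Delta)$, where $d$ is the upper spin minus the lower spin. Put

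$$w=e^{-K_0(1-\cos\theta)},\qquad x=e^{-2K\sin\theta\sin(\theta/2)}.\tag{4}$$

An in-layer bond is *broken* if its spins differ. Its relative weight is $w$ if they differ by $\pm1$, and at most $w^2$ otherwise, because $p\ge4$.

Throughout, $c$ denotes a positive constant depending only on $p$, $C$ a quantity $e^{K/c}$, and $\varepsilon$ a quantity $Cw^c$. Their values may change from line to line. By (3), taking $A$ large makes $\varepsilon$ smaller than any given $1/C$.

We use the following standard facts [9]. Translation invariant Gibbs states minimize the free energy density. Their ergodic components under in-layer translations are Gibbs states. The entropy density of a mixture is the mean of those of its components.

### 2.1. Order within the layers

On a torus of even side $L$, every set $B$ of in-layer bonds satisfies

$$\operatorname{Prob}(\text{all bonds of }B\text{ are broken})\le(p^2e^{8K}w)^{|B|}.\tag{5}$$

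To see this, note that the measure is reflection positive in the planes of sites perpendicular to the layers. Let $B_Q$ be the part of $B$ in the column over a unit square $Q$. The chessboard estimate [10] bounds the probability by $\prod_QP_Q^{1/L^2}$, where $P_Q$ is the probability that all reflected images of $B_Q$ are broken.

These images comprise $L^2|B_Q|/2$ bonds in at most $|B_Q|$ layers. Comparison with the configuration in which those layers are set to zero gives $P_Q\le(pe^{4K}w^{1/2})^{L^2|B_Q|}$. Each bond lies in two columns, and (5) follows.

Now let $\bar\mu$ be any translation invariant Gibbs state. *Almost every ergodic component of $\bar\mu$ under in-layer translations satisfies (5).* The argument is of the type used in [11].

Suppose this fails for some $B$, contained in a cube of side $k$, and call the right side of (5) $q$. By the ergodic theorem there is $t>0$ such that, for large $L$, the following event in a cube of side $L$ has $\bar\mu$-probability at least $t$. There are at least $tL$ heights in $k\mathbb Z$ at each of which, for some coset of $k\mathbb Z^2$, a fraction exceeding $q+t$ of the corresponding translates of $B$ is broken.

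For fixed heights and cosets these translates are disjoint. On the torus any $m$ of them are therefore broken with probability at most $q^m$. The exponential Chebyshev inequality, summed over the $e^{O(L)}$ choices, gives the event a torus probability exponentially small in $L^3$. But the two measures differ on the cube by a factor $e^{O(L^2)}$, a contradiction.

By (5) and the Peierls argument, each layer has a unique infinite component of unbroken bonds. In an ergodic component its spin value $s_\alpha$ is not random. We call $\mu$ a *layered state with profile $s$* if it is a Gibbs state, is invariant under in-layer translations, satisfies (5) and has non-random values $s_\alpha$.

### 2.2. Islands, chains and clusters

Consider up to four independent samples of layered states. A site is a *defect* if some sample differs there from its profile. The nearest-neighbour components of the defect set are called *islands* within a layer and *clusters* in $\mathbb Z^3$. The *perimeter* of an island is the number of bonds crossing its outer boundary. It is 4 for a single site and at least 6 otherwise.

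A *chain* is a sequence of distinct islands, each adjacent to the next. Its *length* is the sum of their perimeters. The length is at least the diameter of the chain plus 2, and at least four times the number of layers met.

For given sites $v_j$ and integers $m_j\ge1$,

$$\operatorname{Prob}(\text{there are disjoint chains starting at the }v_j\text{ with lengths}\ge m_j)\le\prod_j(Cw)^{m_j}.\tag{6}$$

Indeed, the bonds broken in at least one sample satisfy (5) with an extra factor $4^{|B|}$. Hence the islands are finite. Their boundaries are disjoint sets of such bonds. An outer boundary of length $l$ around a given site, together with a starting site for the next island, can be chosen in at most $e^{l/c}$ ways. Summation gives (6). In particular all clusters are finite. The bounds also show that a limit of layered states with converging profiles is a layered state with the limiting profile.

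We shall often exchange two samples on a cluster, as in disagreement percolation and cluster swapping [12, 13]. Suppose they have the same $\Delta$, and their profiles agree on the cluster and its neighbours. Then the exchange is an involution which preserves the defect set and the total energy, and hence the product measure. By passing to the limit, the same holds for a simultaneous exchange of infinitely many such clusters. There are three consequences.

(a) A layered state is determined by $\Delta$ and its profile, since all clusters may be exchanged. It has exponentially decaying correlations and is extremal, since only clusters joining the supports of two observables contribute to their covariance.

(b) If $s_\alpha=s'_\alpha$ for $|\alpha|\le k$, the two states have an in-layer translation invariant coupling in which a spin of layer 0 disagrees with probability at most $\varepsilon^{k+1}$. To obtain it, overwrite the first sample by the second on all clusters contained in $|\alpha|<k$.

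(c) Let $\mu,\mu'$ belong to $\Delta,\Delta'$ and have the same steps for $|\alpha|\le k$. If $\chi$ is a function of $n_{0,1}-n_{0,0}$ with $|\chi|\le2$, then

$$|\mu(\chi)-\mu'(\chi)|\le\varepsilon^{k+1}+\varepsilon|\Delta-\Delta'|.\tag{7}$$

For (7), rotate one state so that the profiles agree, and exchange the clusters meeting the two sites. They reach layer $-k$ or $k+1$ with probability at most $\varepsilon^{k+1}$. Otherwise the exchange alters the energy by at most $C|\Delta-\Delta'|$ times their size, whose mean is at most $\varepsilon$.

### 2.3. Minimal states

Let $f$ be the free energy per site. For a measure $\mu$ invariant under in-layer translations, let $\mu_\alpha$ be the law of layer $\alpha$. For $\alpha<\beta$ put

$$\mathcal A_{\alpha\beta}(\mu)=\mathcal E_{\alpha\beta}(\mu)-\mathcal S_{\alpha\beta}(\mu)-(\beta-\alpha)f.\tag{8}$$

Here $\mathcal E_{\alpha\beta}$ is the energy per unit area of the layers $\alpha+1,\dots,\beta$, including the axial bonds between $\alpha$ and $\beta$. The term $\mathcal S_{\alpha\beta}$ is their entropy per unit area conditional on layer $\alpha$.

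By subadditivity $\mathcal S_{\alpha\beta}$ is an infimum over finite squares, so $\mathcal A_{\alpha\beta}$ is lower semicontinuous in $(\Delta,\mu)$. Since conditioning lowers entropy, $\mathcal A$ is superadditive over adjacent intervals.

Let $Z_{\Lambda,N}(\xi)$ be the partition function of $N$ layers over a square $\Lambda$, with boundary spins $\xi$ below and free boundaries elsewhere. For an invariant law $\pi$ of one layer define

$$g(\pi)=\liminf_{N\to\infty}\ \lim_{\Lambda\uparrow\mathbb Z^2}\Big[-|\Lambda|^{-1}\!\int\ln Z_{\Lambda,N}(\xi)\,\pi(d\xi)-Nf\Big].$$

This is an analogue of the effective potential of Chou and Griffiths [14]. It is finite, because cutting between two layers changes $\ln Z$ by at most $K|\Lambda|$. It is invariant under spin rotations. Changing one boundary spin changes $\ln Z$ by at most $2K$. Hence, by (b), two layered states at the same $\Delta$ whose steps agree for $-k\le\alpha<k$, $k\ge1$, satisfy

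$$|g(\mu_0)-g(\mu'_0)|\le\varepsilon^k.\tag{9}$$

This remains true if $g$ is computed at another value of $\Delta$.

Apply the Gibbs variational inequality to the first $\beta-\alpha$ layers in $Z_{\Lambda,N}$, with the conditional law under $\mu$ as trial measure. This gives, for every $\mu$,

$$\mathcal A_{\alpha\beta}(\mu)\ge g(\mu_\alpha)-g(\mu_\beta).\tag{10}$$

A layered state is called *minimal* if equality holds for all $\alpha<\beta$.

*Almost every component of a translation invariant Gibbs state is minimal.* Indeed, the right side of (10) has mean zero. The left side has mean at most zero, because the mean of $\mathcal S_{\alpha\beta}$ is at least $\beta-\alpha$ times the entropy per site.

Apply (10) to two adjacent layers of a minimal state, with the upper layer rotated. It shows that no rotation lowers the mean axial energy, so $U_\Delta(d_\alpha)\le\min U_\Delta+Cw^4$. Thus all steps of a minimal state are 0 or 1. They are all 0 for $\Delta<\frac12-w$ and all 1 for $\Delta>\frac12+w$.

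Finally, for a joint law $\pi$ of layers $\alpha$ and $\beta$, let $\mathcal P(\pi)$ be the mean logarithm, per unit area, of the partition function between these two boundary layers. Two minimal states at the same $\Delta$ satisfy

$$\mathcal P(\mu_\alpha\otimes\mu'_\beta)+\mathcal P(\mu'_\alpha\otimes\mu_\beta)\le\mathcal P(\mu)+\mathcal P(\mu').\tag{11}$$

To prove this, let $F(\mu_\beta)$ be the in-layer energy minus the entropy of $\mu_\beta$, minus $(\beta-\alpha)f$. The variational inequality applied to layer $\beta$ alone gives

$$g(\mu_\alpha)-g(\mu'_\beta)\le F(\mu'_\beta)-\mathcal P(\mu_\alpha\otimes\mu'_\beta).$$

Applied to the intermediate layers, with the conditional entropy of layer $\beta$ bounded by its entropy, it gives

$$g(\mu_\alpha)-g(\mu_\beta)=\mathcal A_{\alpha\beta}(\mu)\ge F(\mu_\beta)-\mathcal P(\mu).$$

These two inequalities and their counterparts with $\mu$ and $\mu'$ interchanged yield (11).

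## 3. Transfer-matrix method at fixed temperature

### 3.1. Introductory remarks

Put $R=\lfloor1/(2\sqrt x)\rfloor$ for $p\le6$ and $R=\infty$ for $p\ge7$. A word $u$ in the letters 0 and 1, possibly empty, is *admissible* if it has no run of more than $R$ equal letters. This section proves the following thermal counterpart of the non-crossing property of Aubry and Le Daeron [15].

**Exclusion rule.** *If $u$ is admissible, the words $0u0$ and $1u1$ cannot both occur among the steps of minimal states at the same $\Delta$.*

Suppose they occur in $\mu$ and $\mu'$ respectively. Then $|\Delta-\frac12|\le w$. Let $u$ have $N-1$ letters. After a shift and a rotation, the profiles agree on the *window* of layers $1,\dots,N$, with $d_0=d_N=0$ and $d'_0=d'_N=1$.

We work with the two replicas $\nu=\mu\otimes\mu'$. Write $\omega=(n-s,n'-s')$ for the deviations and $\mathcal D$ for the defect set $\{\omega\ne0\}$.

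Let $\varphi_i$ be the factor by which the Boltzmann weight changes when the two bonds from $(i,N)$ to $(i,N+1)$ are reconnected crosswise between the replicas. Then $|\ln\varphi_i|\le4K$, and $\varphi_i=1$ unless $(i,N)\in\mathcal D$. For $\alpha<0$ and $\beta>N+1$, inequality (11) says that

$$\mathbb E\ln\mathbb E\Big[\prod_{i\in\Lambda}\varphi_i\ \Big|\ \omega\text{ outside }\Lambda\times(\alpha,\beta)\Big]\le o(|\Lambda|).\tag{12}$$

We shall contradict (12).

A *pattern* $\eta$ is a finite connected set $\Gamma$ with non-zero deviations assigned to its sites. Its Boltzmann weight relative to $\omega=0$ is $\zeta(\eta)$. We write $\bar\Gamma$ for $\Gamma$ together with its neighbours, and $\varphi(\eta)$ for the product of the $\varphi_i$ over $(i,N)\in\Gamma$.

A pattern is *spanning* if it meets layers 1 and $N$. A *simple* island is a single site with deviation $(\pm1,0)$ or $(0,\pm1)$. A *neck* is a layer of the window in which the pattern consists of one simple island.

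Two patterns have the same *form* if they differ by exchanging the replicas at some sites of the window. Let $\bar\varphi(\eta)$ be the $\zeta$-weighted mean of $\varphi$ over the form of $\eta$. Exchanging the replicas in layers $m+1,\dots,N$ moves the crossed bonds down to those between $m$ and $m+1$. Therefore:

- $\bar\varphi=1$ for a pattern which is not spanning;
- $|\ln\bar\varphi|\le4K$ for a pattern with a neck.

Let $\gamma$ be the expected sum of $\varphi(\eta)-1$, per unit area, over all spanning clusters with a neck. Replacing $\varphi$ by $\bar\varphi$ does not change it. Sections 3.2–3.4 show that

$$\gamma\ge(w^4/C)^N.\tag{13}$$

### 3.2. Formulation in terms of random transfer matrices and vectors

Cut a spanning pattern at its necks, as in Ornstein–Zernike theory [16]. The *pieces* are a lower cap, middle pieces and an upper cap. Each includes its bounding necks and is connected.

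In every piece choose a chain by a rule which depends only on the support and commutes with in-layer translations. In a middle piece it runs from the upper to the lower neck. In a cap it runs from the neck until it first reaches layer 1 or $N$.

In each window layer of the piece, mark the first island of the chain lying in that layer. The marked islands of perimeter at most 40, with their deviations, form the *spine* $S$. Put $\Gamma'=\Gamma\setminus S$. Let $Z(\Gamma')$ be the sum of the relative Boltzmann weights of all deviation fields with support exactly $\Gamma'$.

A *part* is a union of consecutive pieces. Its range of layers ends at its bounding necks and is unbounded on the side of a cap. If the range contains $r$ window layers, define the random variable

$$X(\eta)=w^{-4r}\,\frac{\zeta(\eta)}{Z(\Gamma')}\,\mathbf 1[\mathcal D\cap\bar\Gamma=\Gamma'],\tag{14}$$

ignoring sites and bonds outside the range. Thus the spine is weighted explicitly, while the rest of the pattern must be supplied by the actual defects.

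The in-layer bonds of a neck have weight exactly $w^4$, and $\Gamma'$ avoids the neck layers. So $X$ is multiplicative when parts are joined at a neck. For a whole pattern the Gibbs property gives

$$\nu(\eta\text{ is a cluster})=w^{4N}\,\mathbb EX(\eta).$$

For a function $h$ of the four neck values let $[h]$ be the vector with components $\tau\{h(\tau,0)-h(0,\tau)\}$, $\tau=\pm1$. Fix a site $v$ in layer $m$. Summing $X$ over a class of parts with a bounding neck at $v$ gives such a function. We define:

- $\Psi_m(v)=[h]$ for the parts extending from the lower cap up to $v$;
- $a_m(v)=[h]$ for the lower caps;
- $b_m(v)=-[h]$ for the upper caps.

The sum of $X$ over the middle pieces from $v'$ up to $v$ is a $4\times4$ matrix. For every $\mathcal D$ it commutes with the exchange of replicas, since the profiles agree in the window and the indicator in (14) involves only supports. It therefore acts on the vectors $[h]$ as a $2\times2$ matrix $G(v,v')$, and

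$$\Psi_m(v)=a_m(v)+\sum_{j=1}^{m-1}\ \sum_{v'\text{ in layer }j}G(v,v')\,\Psi_j(v').\tag{15}$$

Exchanging the replicas in layers $m,\dots,N$ of an upper cap turns the weight $\zeta\varphi$ into $\zeta$ and exchanges the neck value. Splitting each pattern at its highest neck therefore gives

$$\gamma=w^{4N}\sum_{m=1}^N\mathbb E\,[\,b_m(v)\cdot\Psi_m(v)\,],\qquad v=(0,m).\tag{16}$$

Absolute convergence of these sums follows from (18) below.

The leading terms come from a straight column of necks. Let $V(d)=e^{U_{1/2}(0)-U_{1/2}(d)}$. Then

$$V(0)=V(1)=1,\qquad V(-1)=V(2)=x,\qquad V(-2)=V(3)=x^{1+2\cos\theta}.$$

At $\Delta=\frac12$, apart from the indicators, a one-site cap contributes $\mathbf e=(1-x)(1,1)^T$ to $a_1$ or $b_N$. Two adjacent necks across a step $d$ contribute the matrix with elements

$$\tau\tau'\,[V(d+\tau-\tau')-V(d+\tau)V(d-\tau')].$$

Explicitly,

$$M_0=(1-x)\begin{pmatrix}1&1\\ \kappa&1\end{pmatrix},\qquad M_1=M_0^T,\qquad\kappa=\frac{x^2-x^{1+2\cos\theta}}{1-x}.\tag{17}$$

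### 3.3. Bounds on the corrections

#### 3.3.1. Sums over spines

Take an independent copy $\omega'$ of $\omega$. Islands and clusters of the union of their defect sets are called *joint*. A *hybrid* is a field which equals $\omega$ or $\omega'$ on each joint island and vanishes elsewhere. Its islands obey (6), because their boundaries are disjoint sets of broken bonds. We allow $X$ to be evaluated in any hybrid.

Consider a part whose chain starts at a given site $v$ and crosses $r$ window layers in one direction. We also allow a spanning pattern without necks which contains a given site $v$ of layer $N$. Its spine and $X$ are defined in the same way, from a chain running from $v$ to layer 1.

Call one of the $r$ layers *clean* if $S$ has a simple island in it and no joint cluster meeting $\bar S\cup\{v\}$ reaches it. When $X\ne0$, a clean layer is a neck.

Let $T_{S,k}$ be the sum of $X$ over the parts of a given type with spine $S$, times the indicator that at least $k$ layers are not clean. With $\|\cdot\|_2$ the $L^2$ norm, we claim

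$$\sum_S\|T_{S,k}\|_2\le C^r\varepsilon^k.\tag{18}$$

Suppose $S$ misses $k_0$ of the layers and has $k_1$ islands which are not simple. Given $S$ and $\mathcal D$, the set $\Gamma'$ is determined: within the range, it consists of the defect components adjacent to $S$ or containing $v$. The sum over the deviations on $\Gamma'$ cancels $Z(\Gamma')$, apart from the bonds touching $S$. Each spine island has at most 100 sites, so

$$T_{S,k}\le C^rw^{2k_1-4k_0}.$$

Let $l$ be the sum of the distances from $v$ to the first spine island and between successive non-adjacent spine islands. If $T_{S,k}\ne0$, the remaining portions of the chosen chain are disjoint chains of actual defects. They bridge these distances and contain $k_0$ islands of perimeter exceeding 40. By (6), this has probability at most $C^r(Cw)^{l/2+20k_0}$.

In addition, the joint clusters meeting $\bar S\cup\{v\}$ must reach at least $k_2=\max(k-k_0-k_1,0)$ layers. They then contain disjoint chains, starting in that set, of total length at least $k_2$. There are at most $C^r2^{k_2}$ ways to distribute this length among the starting sites. So this event has probability at most $C^r(Cw)^{k_2}$.

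The Cauchy–Schwarz inequality now gives

$$\|T_{S,k}\|_2\le C^rw^{2k_1-4k_0}(Cw)^{l/8+5k_0+k_2/4}\le C^r(Cw)^{k/4+l/8}.$$

The sum of $(Cw)^{l/8}$ over all spines is at most $C^r$. This proves (18).

A piece has no necks except its bounding ones. Hence (18) yields

$$\begin{gathered}\sum_{v'\text{ in layer }j}\big\|G(v,v')-\delta_{v',v^-}M_{d_{m-1}}\big\|_2\le\varepsilon^{m-j},\\ \|a_m-\delta_{m,1}\mathbf e\|_2\le\varepsilon^m,\qquad\|b_m-\delta_{m,N}\mathbf e\|_2\le\varepsilon^{N-m+1},\end{gathered}\tag{19}$$

where $v^-$ is the site below $v$. For the three terms with a Kronecker symbol one argues directly. They are bounded by $C$, and they equal their leading values up to $Cw$ unless there is a defect at or next to a neck.

#### 3.3.2. Decoupling

The factors in (15) are correlated. Let $\mathcal F_m$ be the $\sigma$-algebra of the layers $\ge m$, and let $|\cdot|$ be the $\ell^1$ norm of a vector. Put

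$$\psi_m=\mathbb E\Psi_m(v),\qquad\lambda_m=\big\|\mathbb E[\Psi_m(v)\mid\mathcal F_m]\big\|_2,\qquad\lambda_0=1.$$

These do not depend on the position of $v$ in its layer. We claim

$$\big\|\mathbb E[\Psi_m(v)\mid\mathcal F_m]-\psi_m\big\|_2\le\sum_{j=0}^{m-1}\varepsilon^{m-j}\lambda_j.\tag{20}$$

Define hybrids as follows. Put $\omega^{m+1}=\omega$. For $2\le k\le m$, let $\omega^k$ equal $\omega'$ in the layers $\ge m$ and at all sites connected to them by joint defects within the layers $\ge k$. Elsewhere let it equal $\omega$. Define $\omega^1$ likewise, with no restriction on the connecting paths.

By the exchange argument of section 2.2, $\omega^1$ has law $\nu$. It agrees with $\omega'$ in the layers $\ge m$, while $\omega$ is independent of $\omega'$. The left side of (20) is therefore at most

$$\sum_{k=1}^m\big\|\mathbb E[\Psi_m(v;\omega^k)-\Psi_m(v;\omega^{k+1})\mid\omega']\big\|_2.$$

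In the $k$th difference, split each part at its highest neck $v'$ below layer $k$, say in layer $j$. Put $j=0$ if there is none. If $j\ge1$, both hybrids equal $\omega$ in the layers $\le j$. So the difference has the form

$$P_{k0}+\sum_{j=1}^{k-1}\sum_{v'}P_{kj}(v')\,\Psi_j(v';\omega),$$

where $P_{kj}$ depends on $\omega$ only in the layers $\ge j$.

In the layers $\le m$ the two hybrids differ only on joint clusters meeting both layer $k$ and layer $m$. A term of $P_{kj}$ survives only if such a cluster meets its $\bar\Gamma$, and hence its $\bar S$. Then the layers $k,\dots,m$ are not clean. The layers $j+1,\dots,k-1$ are not necks, so they are not clean either. Thus (18) gives

$$\sum_{v'}\|P_{kj}(v')\|_2\le\varepsilon^{m-j},\qquad\|P_{k0}\|_2\le\varepsilon^m.$$

In the conditional expectation we may replace $\Psi_j$ by $\mathbb E[\Psi_j\mid\mathcal F_j]$. The Cauchy–Schwarz inequality in $\omega$ then bounds each term by $\|P_{kj}(v')\|_2\lambda_j$. Summation over $v'$, $j$ and $k$ proves (20).

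### 3.4. The sign of $\gamma$

Fix one $\varepsilon$ for which (19) and (20) hold, and put $\sigma_m=\sum_{j=0}^m\varepsilon^{m-j}\lambda_j$. The matrix $G(v,v')$ in (15) is $\mathcal F_j$-measurable, and $b_m$ is $\mathcal F_m$-measurable. Consequently

$$\begin{gathered}|\psi_1-\mathbf e|\le\varepsilon,\qquad|\psi_m-M_{d_{m-1}}\psi_{m-1}|\le\varepsilon\sigma_{m-1}\quad(m\ge2),\\ \sigma_m\le|\psi_m|+2\varepsilon\sigma_{m-1},\qquad|w^{-4N}\gamma-\mathbf e\cdot\psi_N|\le\varepsilon\sigma_N.\end{gathered}\tag{21}$$

We divide $u$ into blocks whose matrix products have all elements at least $1/C$.

For $p\ge7$ one has $\cos\theta>\frac12$ and $1/C\le\kappa\le1$. Each letter is then a block.

For $p\le6$ one has $-x\le\kappa\le0$. Read $u$ as a sequence of blocks $0^j1$ or $1^j0$ with $1\le j\le R$, possibly followed by a final run. We have

$$M_0^j=(1-x)^j\begin{pmatrix}y_j&z_j\\ \kappa z_j&y_j\end{pmatrix},\qquad y_j=\sum_l\binom j{2l}\kappa^l,\quad z_j=\sum_l\binom j{2l+1}\kappa^l.$$

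Since $j^2|\kappa|\le\frac14$, we get $|y_j-1|\le0.13$ and $|z_j-j|\le0.05j$. As $x$ is small, all elements of $M_1M_0^j$ and of $\mathbf e^TM_0^j$ are at least $\frac12$. Interchanging the two coordinates gives the same with 0 and 1 interchanged.

In both cases the length of a block and all partial products within it are bounded by $C$. We now show inductively that at the start of every block

$$\psi_m\text{ has positive components},\qquad\sigma_m\le2|\psi_m|.$$

This is true for $m=1$. Suppose it holds at $m$, and let $\sigma^*$ be the largest $\sigma_j$ from $m$ to the end $m'$ of the block. Iterating (21) gives $\sigma^*\le C|\psi_m|+C\varepsilon\sigma^*$, so $\sigma^*\le C|\psi_m|$.

Hence $\psi_{m'}$ equals the block product applied to $\psi_m$, up to an error $C\varepsilon|\psi_m|$. Both its components are therefore at least $|\psi_m|/C$. Moreover $\sigma_{m'}\le|\psi_{m'}|+2\varepsilon\sigma^*\le2|\psi_{m'}|$. This completes the induction.

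Let $m$ be the end of the last complete block, or $m=1$ if there is none. The same estimate for the final run gives $w^{-4N}\gamma\ge|\psi_m|/C\ge C^{-N}$. This is (13).

### 3.5. Proof of the exclusion rule

It remains to pass from the mean $\gamma$ to the logarithm in (12). Take $\alpha=-L$ and $\beta=N+L$, with $L\ge N$ to be chosen. Divide the box $\Lambda\times(\alpha,\beta)$ into cells $W$ with $L\times L$ bases. A cluster is *inner* if its $\bar\Gamma$ lies in one cell, and *outer* otherwise.

Let $\mathcal G$ be generated by the clusters whose $\bar\Gamma$ is not contained in the box, together with the forms of the other outer clusters. By Jensen's inequality, (12) also holds with conditioning on $\mathcal G$.

Given $\mathcal G$, the inner clusters of different cells are independent. The conditional expectation is thus a product of three kinds of factors:

- those from clusters reaching the boundary of the box, whose logarithm has mean modulus at most $|\Lambda|\varepsilon^L+o(|\Lambda|)$;
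- $\bar\varphi(\eta)$ for each other outer cluster;
- $\mathbb E[Y'_W\mid\mathcal G]$ for each cell, where $Y'_W$ is the product of $\bar\varphi$ over its inner clusters.

Call a site $v$ of layer $N$ *bad* if it lies in a spanning cluster and at least one of the following holds:

1. The cluster has no neck.
2. The site is within $2\sqrt L$ of the side of its cell.
3. The cluster extends to distance $\sqrt L$ from $v$.
4. Another spanning cluster meets layer $N$ in the same cell.

Use (18) for the first case and (6) for the others. The mean number of bad sites in a cell is then at most

$$\Xi=L^2(\varepsilon w^4)^N+L^{3/2}(Cw^4)^N+L^3\varepsilon^{\sqrt L}+L^4(Cw^4)^{2N}.\tag{22}$$

All sites in layer $N$ of an outer spanning cluster are bad. Factors of the first two kinds therefore cost at most $C\Xi$ per cell in the mean logarithm.

Let the *core* of $W$ be the set of its sites at distance at least $\sqrt L$ from the complement. Put $Y=\bar\varphi(\eta)$ if the core contains exactly one spanning cluster $\eta$ with a neck, and $Y=1$ otherwise. Then $1/C\le Y\le C$.

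Without bad sites $Y'_W=Y$. In general $|\ln(Y'_W/Y)|$ is at most $C$ times their number. Jensen's inequality for the conditional measure weighted by $Y$ gives

$$\mathbb E\ln\mathbb E[Y'_W\mid\mathcal G]\ge\mathbb E\ln\mathbb E[Y\mid\mathcal G]-C\Xi.$$

Assign each spanning cluster to its lexicographically first site in layer $N$. The same comparison then gives $|\mathbb E(Y-1)-L^2\gamma|\le C\Xi$. By (6), also $(\mathbb E(Y-1))^2\le C\Xi$.

The variance of $\mathbb E[Y\mid\mathcal G]$ equals its covariance with $Y$. Exchange two independent samples of $\nu$ on all joint clusters meeting the core or its neighbours. This exchanges the values of $Y$. It leaves the outer clusters unchanged, except with probability at most $CL^3\varepsilon^{\sqrt L}$. So the variance is at most $C\Xi$ as well.

Now use $\ln y\ge(y-1)-C(y-1)^2$ for $y\ge1/C$, together with (13). Each cell contributes to the left side of (12) at least

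$$L^2(w^4/C)^N-C\Xi.\tag{23}$$

Choose $L=\lceil C_1^N\rceil$, where $C_1=e^{K/c}$ is large compared with the constants $C$ above. The second term of (22) is then negligible in (23). For large $A$ the other three are negligible too, for all $N\ge1$ at once. Hence (23) is positive. This contradicts (12) and proves the exclusion rule.

## 4. Derivation of the phase diagram

### 4.1. The stable layer sequences

Put

$$I=(2\sqrt x,\,1-2\sqrt x)\quad(p=4,5,6),\qquad I=(0,1)\quad(p\ge7).\tag{24}$$

The *density* of a translation invariant Gibbs state is the mean of $d_0$. The densities at a given $\Delta$ form a non-empty interval. The set of pairs ($\Delta$, density) is closed. Indeed, by (a), $d_0$ is approximated by the most frequent value of $n_{i,1}-n_{i,0}$ in a large square, uniformly in the state and in $\Delta$.

Let $\mathcal J$ be the set of $\Delta$ at which some density lies in $I$. Let $\mathcal L(\Delta)$ be the set of words occurring in the steps of minimal states.

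For $\Delta\in\mathcal J$ all these words are admissible. This needs proof only for $p\le6$. A density above $1/(R+1)$ forces a word $10^k1$ with $k<R$. The exclusion rule with $u=0^k$ then forbids $0^{k+2}$. Runs of the letter 1 are treated in the same way.

We use two results on words [17, 18]. A set of words is *balanced* if any two of equal length contain numbers of ones differing by at most 1.

- A set closed under taking subwords is balanced unless it contains both $0u0$ and $1u1$ for some $u$ ([18], proposition 2.1.3).
- Sequences whose words lie in one balanced set have a common density $\rho$. The only stationary law on them is that of the steps of (2) with uniformly distributed $\phi$.

The exclusion rule thus shows that $\mathcal L(\Delta)$ is balanced for $\Delta\in\mathcal J$. There is a single density $\rho(\Delta)$, and almost every component of an invariant Gibbs state has a profile (2). By the closedness noted above, $\mathcal J$ is open and $\rho$ is continuous on it.

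### 4.2. Completeness and monotonicity

Let $\Delta<\Delta'$ belong to $\mathcal J$ and put $t=\Delta'-\Delta$. Consider $\chi=(U_\Delta-U_{\Delta'})/(Kt)$ as a function of $n_{0,1}-n_{0,0}$. It satisfies $|\chi|\le2$ and $\chi(1)-\chi(0)\ge c$.

Let $f',g'$ belong to $\Delta'$ and put $\tilde g=g'-g$. A minimal state satisfies (10) with equality at its own parameter and with inequality at the other. The entropy cancels on subtraction. For minimal $\mu$ at $\Delta$ and $\mu'$ at $\Delta'$ this gives

$$\begin{aligned}Kt\,\mu(\chi)&\le f-f'+\tilde g(\mu_1)-\tilde g(\mu_0),\\ Kt\,\mu'(\chi)&\ge f-f'+\tilde g(\mu'_1)-\tilde g(\mu'_0).\end{aligned}\tag{25}$$

Let $r>r'$ and $k\ge1$. Suppose that all step words of length $2k+1$ of the sequences (2) with density $r$ belong to $\mathcal L(\Delta)$, and that those with density $r'$ belong to $\mathcal L(\Delta')$.

For each such word choose a minimal state carrying it at the positions $-k,\dots,k$. Average (25) with the frequencies of the words. The initial and final subwords of length $2k$ have the same distribution, so by (9) the terms $\tilde g$ cancel up to $\varepsilon^k$. The average of $\mu(\chi)-\mu'(\chi)$ is therefore at most $\varepsilon^k/t$.

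For a lower bound, couple the two sequences by using the same uniform $\phi\in[0,1)$. With probability $r-r'$ one has $d_0=1$ and $d'_0=0$, and then $\mu(\chi)-\mu'(\chi)\ge c$. Otherwise $d_0=d'_0$. The steps differ somewhere in $|\alpha|\le j$ with probability at most $(j+1)^2(r-r')$. By (7) the average is at least

$$(r-r')\Big(c-\sum_{j\ge1}(j+1)^2\varepsilon^j\Big)-\varepsilon t-\varepsilon^{k+1}.$$

Combining the two bounds,

$$r-r'\le t+\varepsilon^k/t.\tag{26}$$

First take $r=\rho(\Delta)$, $r'=\rho(\Delta')$ and let $k\to\infty$. This shows that $\rho(\Delta)+\Delta$ is non-decreasing on $\mathcal J$.

Next let $r'<r$ be consecutive fractions with denominators at most $Q$. The words of length $Q$ of (2) are fixed by the cyclic order of the points $j\rho \bmod 1$, $0\le j\le Q$. They are therefore the same for all $\rho\in(r',r)$. They include the words for $r$ and $r'$, which persist under small changes of $\rho$ when $\phi$ is generic.

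If $\rho(\Delta)$ and $\rho(\Delta')$ both lie in $(r',r)$, then (26) applies with $k=\lfloor(Q-1)/2\rfloor$ and $r-r'\ge Q^{-2}$. Hence

$$t\ge\tfrac12Q^{-2}\qquad\text{or}\qquad t\le2Q^2\varepsilon^k.$$

For large $Q$, the set where $\rho\in(r',r)$ is thus covered by $O(Q^2)$ intervals of length $2Q^2\varepsilon^k$. There are at most $Q^2$ pairs $(r',r)$. So the closure of the set where $\rho$ is irrational has box dimension zero, and in particular measure zero.

Outside this closure $\rho$ is continuous and rational, and hence locally constant. The non-decreasing function $\rho(\Delta)+\Delta$ therefore has derivative 1 almost everywhere. Its increments are at least the integrals of its derivative. So $\rho$ itself is non-decreasing on each component of $\mathcal J$.

At a point outside $\mathcal J$ the densities lie either all below $I$ or all above it. These two types of points form disjoint closed sets, containing $\Delta=0$ and $\Delta=1$ respectively. By monotonicity, every component of $\mathcal J$ begins at a point of the first type and ends at one of the second. A point of the second type to the left of one of the first would produce a component with the opposite order. Hence $\mathcal J$ is a single interval, and $\rho$ maps it onto $I$.

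### 4.3. Stability of all commensurate phases

Suppose a rational $r=P/q\in I$ were attained at a single point $\Delta_*$ only. Choose $\Delta_l\to\Delta_*$ with irrational densities $\rho_l\downarrow r$. Choose minimal states with profiles $\lfloor\rho_l\alpha+\phi_l\rfloor$, where $0<\phi_l<|\rho_l-r|$.

A subsequence converges to a layered state $\mu^+$ at $\Delta_*$. Its profile is $\lfloor r\alpha\rfloor$ for $\alpha\ge0$ and $\lceil r\alpha\rceil-1$ for $\alpha<0$. The $q$ steps between layers $-q$ and 0 contain $P+1$ ones.

This state is minimal. Its two tails have the same periodic step sequence, up to a shift. For every $k$ there are thus $\alpha<-k$ and $\beta>k$ around which the steps agree up to distance $k$. The same holds for the approximating states with large $l$. By their minimality and (9), they satisfy $\mathcal A_{\alpha\beta}\le\varepsilon^k$.

By lower semicontinuity and (9), the two sides of (10) for $\mu^+$ differ by at most $2\varepsilon^k$. This difference is non-negative and superadditive. Letting $k\to\infty$ shows that it vanishes on every interval.

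In the same way, $\rho_l\uparrow r$ gives a minimal state at $\Delta_*$ in which $q$ consecutive steps contain $P-1$ ones. Then $\mathcal L(\Delta_*)$ is not balanced, contrary to section 4.1. So every rational density in $I$ occupies an interval of positive length.

### 4.4. Summary

Section 4.1 provides a layered state $\mu^\phi$ with profile (2) for almost every $\phi$. Limits from the right provide it for every $\phi$, and it is unique by (a).

Call a Gibbs state *periodic* if it is invariant under a subgroup of $\mathbb Z^3$ of finite index. The average of such a state over translations and spin rotations is $p^{-1}\int_0^p\mu^\phi\,d\phi$. The state is therefore itself a mixture of the $\mu^\phi$. An axial shift acts by $\phi\mapsto\phi+\rho \bmod p$, so for irrational $\rho$ the mixture must be uniform. We have proved the following.

**Theorem.** *For every $p\ge4$ there is a constant $A$ with the following property. Let $J_0\ge AJ$ and $0<k_BT\le J/A$, and define $I$ by (4) and (24). Then there are an open interval $\mathcal J\subset[\frac12-w,\frac12+w]$ and a continuous non-decreasing function $\rho$ from $\mathcal J$ onto $I$ such that:*

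1. *For each $\Delta\in\mathcal J$ and each $\phi$ there is an extremal Gibbs state $\mu^\phi$, with exponentially decaying correlations, such that at every site*
$$\mu^\phi\big(n_{i,\alpha}\not\equiv\lfloor\rho(\Delta)\alpha+\phi\rfloor \bmod p\big)\le Cw^4\ll1.$$
*Every periodic Gibbs state is a mixture of these states.*
2. *Every rational value in $I$ is attained on an interval of positive length, and every irrational value at exactly one point.*
3. *The staircase is complete: $\rho$ is locally constant outside a closed set of box dimension zero.*
4. *If $\rho(\Delta)$ is irrational, there is exactly one periodic Gibbs state. It is the uniform mixture of the quasiperiodic states $\mu^\phi$. No extremal Gibbs state is periodic.*

### 4.5. Comparison with other work

For $p=4$ one has $\kappa=-x$. The matrices (17) are then those of [5] at $\Delta=\frac12$, up to transposition, a sign convention and the factor $w^4$. Since $I\to(0,1)$ as $T\to0$, the theorem proves the conclusion of [5] that every structure combination phase springs from the multiphase point. It adds that all these phases with $\rho\in I$ are present at one and the same temperature, with no first-order transition between them. It also supplies the incommensurate phases and covers all $p>4$.

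For $p=4$ the leading term $\mathbf e^TM_0^k\mathbf e$ is a positive multiple of $\sin[(k+2)\arctan\sqrt x]$. It first changes sign at $k\approx\pi/\sqrt x$, which is the cut-off of long periods found in [5]. The margins in (24) thus have the order suggested by the formal expansion. We make no statement about the phases inside them. For $p\ge7$ the sign of $\kappa$ is reversed and there is no cut-off.

Van Enter, Miękisz and Zahradník [19] constructed non-periodic layered states in three dimensions with many-body interactions of infinite range. They left the uniqueness of the invariant state open. Miękisz and Taati [20] obtained non-periodic states with a finite-range interaction in four dimensions. Statement 4 holds in three dimensions for a nearest-neighbour pair interaction and includes uniqueness. However, $\Delta$ has to be tuned with $T$, and the model has periodic ground states. The quasicrystal problem as formulated in [20] is therefore a different question.

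Sloped integer height functions pose a related layering problem. For convex gradient interactions, Sheffield [13] proved strict convexity of the surface tension by cluster swapping. Their rigidity in three and more dimensions is studied by Adhikari, Gheissari and Peled [21]. The clock interaction is periodic and not convex, and the required sign is obtained here from (13).

## 5. Conclusions

At every sufficiently low temperature, the strongly anisotropic chiral clock model with $p\ge4$ has a complete devil's staircase over the range (24). The plateaus accumulate at uncountably many incommensurate phases. The main step is the exclusion rule, in which the corrections to the transfer-matrix product are controlled uniformly in the length of the layer sequence.

The constant $A$ has not been evaluated. The isotropic model, the margins for $p\le6$ and the transition to the paraphase are not covered.
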